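\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{mainlemma}[lemma]{Main Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{theo}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{exam}[lemma]{Example}
\newtheorem{rems}[lemma]{Remarks}
\newtheorem{nota}[lemma]{Notation}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\Aff}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\kg}{{\rm g}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Kron}{{\rm Kron}}
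\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\term}[1]{\emph{\textbf{#1}}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\begin{center}
{\Large\bf On the positivity of Kronecker coefficients:\\[2mm] resultant modules}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
To three monic polynomials over a valuation ring we attach three torsion modules,
called resultant modules.
We prove that a triple of partitions occurs as the invariant factors of these modules
if and only if some multiple of it has a nonzero Kronecker coefficient.
This holds for all numbers of rows.
It is an analogue, for the Kronecker cone, of the description of nonzero
Littlewood-Richardson coefficients by invariant factors.
For a generic triple we also count the polynomials that realize it with prescribed
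subresultants.
Both results extend to every polynomial representation of a product of general linear groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\lambda$, $\mu$, $\nu$ be partitions of $n$ and let $\chi^\lambda$, $\chi^\mu$, $\chi^\nu$ be the
corresponding irreducible characters of the symmetric group.
Their \term{Kronecker coefficient} is
\begin{equation*}
\kg(\lambda,\mu,\nu)=\pair{\chi^\lambda\otimes\chi^\mu}{\chi^\nu}.
\end{equation*}
Two questions have driven the study of these numbers: how to count them without signs, and
when they are different from zero.
E.~Vallejo and P.~D.~S\'anchez Salazar~\cite{vs} write them as alternating sums of numbers
of $3$-way tables in column-row polytopes.
Because of the cancellations, the existence of such a table is necessary for positivity but not
sufficient, not even after scaling the partitions.

Our purpose is to give a model that is exact for positivity up to scaling.
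The \term{Kronecker cone} $\Kron(p,q,r)$ is the set of triples of weakly decreasing nonnegative
rational vectors $(\lambda,\mu,\nu)\in\QQ^p\times\QQ^q\times\QQ^r$ such that
$\kg(k\lambda,k\mu,k\nu)>0$ for some positive integer $k$.
Let $\OO$ be the ring of complex Puiseux series in $t$ with nonnegative exponents.
Take three monic polynomials in $\OO[x]$,
\begin{equation*}
f_1=\prod_{i=1}^p(x-\alpha_i),\qquad f_2=\prod_{j=1}^q(x-\beta_j),\qquad f_3=\prod_{k=1}^r(x-\gamma_k),
\end{equation*}
such that no sum $\alpha_i+\beta_j+\gamma_k$ is zero.
By the Smith normal form there are rational numbers $\lambda_1\ge\dots\ge\lambda_p\ge0$ with
\begin{equation}\label{eq:module}
\OO[x]\Big/\Bigl(f_1,\ \prod_{j,k}(x+\beta_j+\gamma_k)\Bigr)\ \cong\
\OO/(t^{\lambda_1})\oplus\dots\oplus\OO/(t^{\lambda_p}).
\end{equation}
We call this a \emph{resultant module}.
Exchanging the roles of the polynomials gives two more, with exponents $\mu$ and $\nu$.
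Our first main result, Theorem~\ref{theo:kron}, is that
\begin{equation}\label{eq:main}
\boxed{\ \Kron(p,q,r)=\{\text{triples $(\lambda,\mu,\nu)$ obtained from some $f_1,f_2,f_3$}\}\ }
\end{equation}
for all $p$, $q$, $r$.
No convex hull or closure is taken, and repeated parts and zero parts are allowed.
Thus the whole cone is parametrized by $p+q+r$ scalars, through linear algebra on matrices of
sizes $p$, $q$ and $r$.

When the parts are distinct, they are the valuations of the quotients of consecutive
subresultants of the two polynomials in~\eqref{eq:module}.
Prescribing these quotients gives $p+q+r-2$ equations in as many unknowns.
Our second main result, Theorem~\ref{theo:count}, counts the solutions over $\OO$ for a generic triple.
Their number is the dimension of the orbifold cohomology of the space of tensors in
$\CC^p\otimes\CC^q\otimes\CC^r$ with marginal spectra $\lambda$, $\mu$, $\nu$, taken up to
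unitary changes of bases.

We prove both results for an arbitrary polynomial representation of a product of general linear
groups (Theorems~\ref{theo:count} and~\ref{theo:types}), so they also apply to plethysm.
As a consequence, the linear inequalities valid for nonzero Kronecker coefficients are exactly the
multiplicative inequalities that hold, up to a constant, among the singular values of three explicit complex matrices
(Corollary~\ref{coro:singular}).

The model for~\eqref{eq:main} is a theorem of J.~A.~Green and T.~Klein~\cite{klein}:
a Littlewood-Richardson coefficient is nonzero if and only if its partitions are the invariant
factors of a torsion module over a discrete valuation ring, a submodule and the quotient.
W.~Fulton's survey~\cite{fulton} explains how this ties invariant factors to highest weights, to
eigenvalues and to singular values.
For Kronecker coefficients the link with eigenvalues is known.
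It is the quantum marginal problem, treated by A.~Klyachko~\cite{kly} and by M.~Christandl, A.~Harrow and
G.~Mitchison~\cite{chm}.
Inequalities for the cone were obtained by A.~Berenstein and R.~Sjamaar~\cite{bs},
Klyachko~\cite{kly}, N.~Ressayre~\cite{res}, and M.~Vergne and M.~Walter~\cite{vw}.
Each of them requires a Schubert coefficient or a symbolic determinant to be nonzero.
As far as we know, no description by invariant factors has been given or conjectured.

Our equations have a different origin.
For a torus they are V.~Batyrev's relations in quantum cohomology~\cite{bat}.
In that case the count of solutions is due, in the language of potentials, to E.~Gonz\'alez and
C.~Woodward~\cite{gw}, who also compare two wall-crossing formulas.
For nonabelian groups they are a form of the Bethe equations of N.~Nekrasov and S.~Shatashvili~\cite{ns}.
They express the section attached to a representation by C.~Teleman~\cite{tel} in the Toda
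coordinates that A.~Givental and B.~Kim~\cite{gk} use for flag manifolds.
That theory, see also~\cite{pt}, leads one to expect a count like the one in Theorem~\ref{theo:count},
and it suggested our construction.
The proofs do not use quantum cohomology.

We do not obtain a positive rule for $\kg(\lambda,\mu,\nu)$ itself.
Such rules are known when one partition is a hook (J.~Blasiak~\cite{bla}) or has two rows
(A.~Lauda and G.~Panova~\cite{lp}), and for almost all triples (I.~Pak and Z.~Slonim~\cite{ps}).
Nor can the scaling be dropped from~\eqref{eq:main}, see Remarks~\ref{rems:final}.
Without scaling, positivity is NP-hard~\cite{imw}.

The plan is as follows.
Section~\ref{sec:kron} recalls moment cones.
Section~\ref{sec:hankel} states the Main Lemma, which reads invariant factors from Hankel
determinants; its proof is postponed to Section~\ref{sec:proofs}.
Resultant modules are defined in Section~\ref{sec:modules}.
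In Sections~\ref{sec:solutions} and~\ref{sec:reduced} we show that the number of solutions and the
orbifold Euler characteristic obey the same recursion.
The main theorems are deduced in Section~\ref{sec:main}, and Section~\ref{sec:cons} contains an
example and some consequences.

\section{Kronecker coefficients and moment cones}\label{sec:kron}

We write $[n]=\{1,\dots,n\}$.
Let $G=\prod_a\GL(n_a,\CC)$ be a finite product and let $I$ be the set of pairs $(a,i)$ with $i\in[n_a]$.
Weights of $G$ are vectors in $\ZZ^I$, and $\pair{\cdot}{\cdot}$ now denotes the standard bilinear form.
The positive roots are the vectors $e_{a,i}-e_{a,j}$ with $i<j$; sums and products over them are
indexed by $\delta>0$.
A vector $\theta\in\RR^I$ is \term{dominant} if $\theta_{a,1}\ge\dots\ge\theta_{a,n_a}$ for each $a$, and
\term{strict} if all these inequalities are strict.
To \term{sort} a vector is to make it dominant by permuting the coordinates of each factor.

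Throughout, $V$ is a finite dimensional polynomial representation of $G$ without trivial summands.
Its multiset of weights $\Omega$ consists of nonzero vectors with nonnegative entries.
Fix a Hermitian product $(\cdot,\cdot)$ on $V$ that is invariant under the unitary groups.
The \term{moment map} sends $v\in V$ to the tuple of Hermitian matrices $\Phi(v)=(\Phi_a(v))$ such that
$\sum_a{\rm tr}(\Phi_a(v)X_a)=(Xv,v)$ for all $X$ in the Lie algebra of $G$.
If $v_\omega$ are the coordinates of $v$ in an orthonormal basis of weight vectors, then
\begin{equation}\label{eq:diag}
\text{the diagonal of $\Phi(v)$ is }\ \sum_{\omega\in\Omega}|v_\omega|^2\,\omega .
\end{equation}
Hence $\Phi$ is proper and, by equivariance, each $\Phi_a(v)$ is positive semidefinite.

The \term{moment cone} $\Delta(V)\subseteq\RR^I$ is the set of sorted spectra of the tuples $\Phi(v)$.
It is a rational convex polyhedral cone.
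A rational vector $\theta$ lies in it if and only if, for some positive integer $k$, the irreducible
representation with highest weight $k\theta$ occurs in $\Sym(V)$ (see~\cite{ness,sja,vw}).
For $V=\CC^p\otimes\CC^q\otimes\CC^r$ the multiplicities in $\Sym(V)$ are the Kronecker coefficients, so
\begin{equation}\label{eq:kroncone}
\Kron(p,q,r)=\Delta(\CC^p\otimes\CC^q\otimes\CC^r)\cap\QQ^{p+q+r}.
\end{equation}

We need general $V$ in order to argue by induction.
A vector $\xi\in\CC^I$ splits each set $\{a\}\times[n_a]$ into \term{blocks}, the level sets of $\xi$.
We order each block by the index $i$.
Let $G_\xi\subseteq G$ be the product of the general linear groups of the blocks.
It acts on the sum $V_\xi$ of the weight spaces with $\pair\omega\xi=0$.

\begin{lemma}\label{lem:levi}
Sorting a vector of $\Delta(V_\xi)$ gives a vector of $\Delta(V)$.
\end{lemma}
\begin{proof}
Let $v\in V_\xi$ and let $E_\delta$ be the elementary matrix of a root with $\pair\delta\xi\ne0$.
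Then $E_\delta v$ is orthogonal to $V_\xi$.
So $\Phi(v)$ is block diagonal, and it coincides with the moment map of $G_\xi$ at $v$.
\end{proof}

Let $\Lambda$ be the lattice of integer points in the linear span of $\Omega$, and let $m$ be its rank.
We abbreviate $\Lambda\otimes\QQ$ to $\Lambda_\QQ$, and likewise for other fields.
We call $V$ \term{full} if $\Lambda$ contains all roots.
A vector of $\Lambda_\QQ$ is \term{generic} if it lies in no proper subspace of $\Lambda_\QQ$ spanned by weights.
The representation in~\eqref{eq:kroncone} is full.
Its lattice is defined by $|\lambda|=|\mu|=|\nu|$ and has rank $p+q+r-2$.

\section{Hankel determinants}\label{sec:hankel}

Let $\KK=\bigcup_k\CC((t^{1/k}))$, an algebraically closed field.
Let $\val$ be its valuation, $\OO$ the valuation ring and $\mm$ the maximal ideal.
A bar denotes reduction modulo $\mm$.
For nonzero $y$, $y'$ we write $y\approx y'$ if $y/y'\in1+\mm$.
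These notations apply to vectors coordinatewise.

Let $f\in\OO[x]$ be monic of degree $n$, and let $R\in\OO[x]$ have no zero in common with $f$.
There are unique rationals $\theta_1\ge\dots\ge\theta_n\ge0$ with
$\OO[x]/(f,R)\cong\bigoplus_i\OO/(t^{\theta_i})$.
We call $\theta$ the \term{type} and denote it by $\type(f,R)$.
It does not change when $R$ is multiplied by a unit modulo $f$.

Let $\ell_f(w)$ be the coefficient of $x^{n-1}$ in the remainder of $w$ modulo $f$.
This is the sum of the finite residues of $w/f$.
Put $\tau_0=1$ and, for $k\in[n]$,
\begin{equation*}
\tau_k(f,R)=(-1)^{\binom k2}\det\bigl(\ell_f(Rx^{i+j})\bigr)_{0\le i,j<k}.
\end{equation*}
Up to sign these are the principal subresultants of $f$ and the remainder of $R$.
If the zeros $\sigma_i$ of $f$ are distinct, the Cauchy-Binet formula gives
\begin{equation}\label{eq:sylvester}
\tau_k(f,R)=\sum_{J\subseteq[n],\ |J|=k}\ \frac{\prod_{i\in J}R(\sigma_i)}{\prod_{i\in J,\,j\notin J}(\sigma_i-\sigma_j)}.
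\end{equation}
In particular $\tau_n=\prod_iR(\sigma_i)$, for every $f$.
If no $\tau_k$ vanishes, we say that $Q(f,R)=(Q_1,\dots,Q_n)$ is defined and put
\begin{equation*}
Q_i=\tau_{n+1-i}/\tau_{n-i}.
\end{equation*}

The next two lemmas are proved in Section~\ref{sec:proofs}.

\begin{mainlemma}\label{lem:main}
Let $f$ and $R$ be as above.

(1) If $Q(f,R)$ is defined and $\val Q(f,R)$ is dominant, then $\val Q(f,R)=\type(f,R)$.

(2) There is $u\in\CC[x]$, a unit modulo $f$, such that $Q(f,uR)$ is defined and has valuation $\type(f,R)$.

(3) If $\type(f,R)$ is strict, then $Q(f,R)$ is defined and has valuation $\type(f,R)$.
If moreover $\bar f=(x-b)^n$ and $u\in\OO[x]$ satisfies $\bar u(b)\ne0$, then $Q(f,uR)\approx\bar u(b)\,Q(f,R)$.
\end{mainlemma}

For $b\in\CC$ let $f_b$ be the monic factor of $f$ formed with the zeros that reduce to $b$.
By the Chinese remainder theorem, $\type(f,R)$ is the sorted union of the types of the pairs $(f_b,R)$.

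\begin{lemma}\label{lem:split}
Suppose that $\theta=\type(f,R)$ is strict.
Let $\xi_i$ be the number $b$ such that $\theta_i$ is a part of $\type(f_b,R)$, and let $j$ be the
position of this part. Then
\begin{equation*}
Q_i(f,R)\approx Q_j(f_{\xi_i},R)\,
\frac{\prod'_{k>i}(\xi_k-\xi_i)}{\prod'_{k<i}(\xi_i-\xi_k)},
\end{equation*}
where the prime indicates that vanishing factors are omitted.
\end{lemma}

\section{Resultant modules}\label{sec:modules}

Let $f=(f_a)$ be a tuple of monic polynomials with $\deg f_a=n_a$, and let $\sigma=(\sigma_{a,i})$ list their zeros.
The product $\prod_{\omega\in\Omega}\pair\omega\sigma^{\omega_{a,i}}$ is symmetric in the zeros of $f_a$
other than $\sigma_{a,i}$, and in the zeros of each of the other polynomials.
So there is a unique polynomial $R_a(x)$ of degree less than $n_a$, whose coefficients are integer polynomials
in the coefficients of $f$, such that
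\begin{equation*}
R_a(\sigma_{a,i})=\prod_{\omega\in\Omega}\pair\omega\sigma^{\omega_{a,i}}\qquad(i\in[n_a])
\end{equation*}
identically in $\sigma$.

\begin{defi}
The tuple $f$ is \term{admissible} if $\sigma\in\OO^I$ and no $\pair\omega\sigma$ is zero.
Its \term{resultant modules} are the quotients $\OO[x]/(f_a,R_a)$.
We put $\type(f)=(\type(f_a,R_a))_a\in\QQ^I$ and call this vector a \term{type of $V$}.
When it is defined, we put $Q(f)=(Q(f_a,R_a))_a$.
\end{defi}

For $V=\CC^p\otimes\CC^q\otimes\CC^r$ these are the modules of the introduction.
Since no weight is zero, a tuple over $\OO$ is admissible exactly when all $\tau_{n_a}(f_a,R_a)$ are nonzero.

The span of $\Omega$ is stable under permutations of the coordinates of each factor.
Hence the roots of a given factor $\GL(n_a)$ either all lie in it or are all orthogonal to it.
In the second case the factor acts through its determinant, and both $\Phi_a(v)$ and $R_a$ are scalars.
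We may then replace $\GL(n_a)$ by $\GL(1)$ and $f_a$ by $x-\sum_i\sigma_{a,i}$.
The only effect on moment cones and on types is that $n_a$ equal coordinates are replaced by one.
In this way \emph{every representation can be made full}.

Suppose that $V$ is full.
A vector $z$ orthogonal to $\Omega$ is then constant on each factor.
For integer $z$ this gives
\begin{equation}\label{eq:norm}
\prod_a\tau_{n_a}(f_a,R_a)^{z_a}=\prod_{\omega\in\Omega}\pair\omega\sigma^{\pair\omega z}=1 .
\end{equation}
Therefore $\type(f)\in\Lambda_\QQ$, and $Q(f)$ lies in the torus
\begin{equation*}
\TT=\Lambda\otimes\KK^*\subseteq(\KK^*)^I,\qquad \TT\cong(\KK^*)^m .
\end{equation*}
By the preceding paragraph, \emph{types lie in the span of the weights} also when $V$ is not full.

Still assuming $V$ full, let $\Aff\cong\KK^m$ be the affine space of tuples with $\sigma\in\Lambda_\KK$.
This is a linear condition on the sums of the zeros of the $f_a$.
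Let $\Aff(\OO)$ be the set of its points with coefficients in $\OO$.
Translating $\sigma$ by a vector of $\OO^I$ orthogonal to $\Omega$ changes neither $\type(f)$ nor $Q(f)$,
and $\Aff(\OO)$ contains exactly one tuple from each class of translates.

For $w\in\KK^*$ and $\omega\in\ZZ^I$ write $w^\omega=(w^{\omega_{a,i}})\in(\KK^*)^I$, and put
\begin{equation}\label{eq:C}
C(\xi)=\prod_{\omega\in\Omega,\ \pair\omega\xi\ne0}\pair\omega\xi^{\omega}
\prod_{\delta>0,\ \pair\delta\xi\ne0}\bigl(-\pair\delta\xi\bigr)^{\delta}.
\end{equation}
If $\xi=\bar\sigma$, grouping the zeros by blocks gives a tuple $f^\xi$ for $G_\xi$.
We take its type and its vector $Q$ with respect to $V_\xi$.

\begin{prop}\label{prop:label}
Let $f$ be admissible and $\xi=\bar\sigma$. Then $\type(f)$ is obtained by sorting $\type(f^\xi)$.
If $\type(f)$ is strict, the zeros can be ordered so that $\type(f^\xi)=\type(f)$.
This condition determines $\xi$, and it implies
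\begin{equation*}
Q(f)\approx C(\xi)\,Q(f^\xi).
\end{equation*}
\end{prop}
\begin{proof}
Let $B$ be the block containing $(a,i)$ and let $f_B$ be its polynomial.
Write $V=V_\xi\oplus V'$ as a representation of $G_\xi$, and let $R_B$ and $u_B$ be the polynomials attached
to the block $B$ by $V_\xi$ and by $V'$.
Then $R_a\equiv u_BR_B$ modulo $f_B$, and
\begin{equation*}
\bar u_B(\xi_{a,i})=\prod_{\pair\omega\xi\ne0}\pair\omega\xi^{\omega_{a,i}}\ne0 .
\end{equation*}
So $u_B$ is a unit modulo $f_B$, which proves the first assertion.
If the type is strict, each part comes from exactly one block.
Thus $\xi$ has to be the vector of Lemma~\ref{lem:split}.
That lemma gives the second product in~\eqref{eq:C}, and Main Lemma~\ref{lem:main}(3) gives the first.
\end{proof}

When $\type(f)$ is strict we call this $\xi$ the \term{label} of $f$.

\section{The number of solutions}\label{sec:solutions}

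In this section and the next one $V$ is full.
Solutions are always counted with multiplicity.

The field $\FF$ of real Puiseux series, ordered so that $t>0$, is real closed, and $\KK=\FF(\sqrt{-1})$.
So we may use the absolute value $|y|\in\FF$ and semialgebraic sets over $\FF$.
Intervals and paths are taken over $\FF$, and topological terms refer to the order topology.
The word \emph{real} is reserved for elements of $\RR$.
Put $\|f\|=\max|\sigma_{a,i}|$.
Then $\sigma\in\OO^I$ if and only if $\|f\|$ is less than some real number, and $\bar\sigma=0$ if and only if it
is less than every positive real number.

\begin{lemma}\label{lem:degree}
Let $U\subseteq\KK^m$ be open and semialgebraic.
For $s\in[0,1]$ let $F_s\colon U\to\KK^m$ be given by quotients of polynomials whose coefficients are
continuous semialgebraic functions of $s$ and whose denominators do not vanish on $U$.
Suppose that $\{(s,f): F_s(f)=0\}$ is closed and bounded in $[0,1]\times\KK^m$.
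Then the number of zeros of $F_s$ is finite and independent of $s$.
\end{lemma}
\begin{proof}
Over $\CC$ a compact analytic set is finite, the multiplicity of a zero is its local degree, and the
degree is a homotopy invariant.
For data of bounded complexity the multiplicities are bounded, so the statement is a first order sentence.
It holds over $\FF$ by the Tarski-Seidenberg principle~\cite[Chapter~5]{bcr}.
\end{proof}

\begin{lemma}\label{lem:move}
(1) Let $y(s)$ be a semialgebraic path in $\TT$ and let $\rho>0$ be real.
If no $f\in\Aff$ with $\|f\|=\rho$ satisfies $Q(f)=y(s)$ for any $s$, then the number of solutions with
$\|f\|<\rho$ is finite and independent of $s$.

(2) Any $y,y'\in\TT$ are joined by a semialgebraic path whose valuation stays on the segment from
$\val y$ to $\val y'$.
\end{lemma}
\begin{proof}
(1) Apply Lemma~\ref{lem:degree} to the set where $\|f\|<\rho$ and $Q(f)$ is defined.
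The equation prescribes each $\tau_k(f_a,R_a)$ as a nowhere vanishing continuous function of $s$.
So $Q$ is defined at every limit point of the set of solutions, and this set is closed.

(2) A unit $w$ of $\OO$ is joined to $1$ through units: move $|w|$ linearly to $1$ and then follow the unit circle.
So we may assume $y=t^\theta$ and $y'=t^{\theta'}$.
Choose a positive integer $k$ with $k(\theta'-\theta)\in\Lambda$ and use $t^\theta s^{k(\theta'-\theta)}$ for $t^{1/k}\le s\le1$.
\end{proof}

Let $\theta\in\Lambda_\QQ$ be strict and generic, and choose $y\in\TT$ with $\val y=\theta$.
If $f\in\Aff(\OO)$ satisfies $Q(f)=y$, then it has type $\theta$ by Main Lemma~\ref{lem:main}(1).
Let $\xi\in\Lambda_\CC$ be its label.
As $\theta$ is a type of $V_\xi$, it lies in the span of the weights orthogonal to $\xi$.
Since $\theta$ is generic, $\xi=0$.
Thus all solutions in $\Aff(\OO)$ satisfy $\|f\|<\rho$, for every real $\rho>0$.
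By Lemma~\ref{lem:move} the number
\begin{equation*}
N(\theta)=\#\{f\in\Aff(\OO): Q(f)=y\}
\end{equation*}
is finite and does not depend on $y$.
It is also constant along every segment whose rational points are strict and generic.

\begin{nota}\label{nota:wall}
Let $\theta^0\in\Lambda_\QQ$ be strict.
Suppose that it lies in exactly one proper subspace spanned by weights, and that this subspace is a hyperplane.
Choose a normal vector $H\in\Lambda_\QQ$ with $\pair\Lambda H=\ZZ$, and $\eta\in\Lambda$ with $\pair\eta H=1$.
Put $\theta^\pm=\theta^0\pm\varepsilon\eta$, where the rational $\varepsilon>0$ is so small that all rational points of the
segment $[\theta^-,\theta^+]$ other than $\theta^0$ are strict and generic. Let
\begin{equation*}
c=\sum_{\omega\in\Omega}\pair\omega H+\sum_{\delta>0}\pair\delta H\ \in\ZZ .
\end{equation*}
The representation $V_H$ of $G_H$ is full, its lattice $\Lambda\cap H^\perp$ has rank $m-1$, and $\theta^0$ is strict
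and generic for it.
Objects attached to $V_H$ carry the subscript $H$.
\end{nota}

\begin{prop}\label{prop:N}
$N(\theta^+)-N(\theta^-)=c\,N_H(\theta^0)$.
\end{prop}
\begin{proof}
Let $\chi\colon\TT\to\KK^*$ be the character with $\chi(w^\omega)=w^{\pair\omega H}$. Its kernel is $\TT_H$.
By~\eqref{eq:C}, $\chi(C(zH))=C_0z^c$ for a constant $C_0\in\CC^*$.

Suppose that $f\in\Aff(\OO)$ has type $\theta^0$ and label $\xi\ne0$.
The weights orthogonal to $\xi$ span a proper subspace containing $\theta^0$.
Hence $\xi=zH$ with $z\in\CC^*$, and Proposition~\ref{prop:label} gives
\begin{equation}\label{eq:z}
\chi(Q(f))\approx C_0z^c .
\end{equation}

Put $y^0=t^{\theta^0}$, so that $\chi(y^0)=1$.
Consider the equation $Q(f)=y^0w^\eta$ for $-\varepsilon\le\val w\le\varepsilon$, in the ball
$\|f\|<\rho\max|H_{a,i}|$ with $\rho$ real.
By~\eqref{eq:z}, a solution on the boundary of the ball can exist only if $\val w=0$ and $\bar w=C_0z^c$
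for some $z$ with $|z|=\rho$.

If $c=0$, take $w=-C_0s$ with $t^\varepsilon\le s\le t^{-\varepsilon}$.
No solution reaches the boundary, so $N(\theta^+)=N(\theta^-)$.

Let $c\ne0$.
If $|C_0|\rho^c>1$, the path $t^\varepsilon\le w\le1$ shows that the ball contains $N(\theta^+)$ solutions of $Q(f)=y^0$.
If $|C_0|\rho^c<1$, the path $1\le w\le t^{-\varepsilon}$ shows that it contains $N(\theta^-)$ of them.
Therefore $N(\theta^+)-N(\theta^-)$ is the sign of $c$ times the number of solutions of $Q(f)=y^0$ in $\Aff(\OO)$ with nonzero label.
The equation $C_0z^c=1$ has $|c|$ roots.
It remains to show that for each root $z_0$ there are exactly $N_H(\theta^0)$ solutions with label $z_0H$.

For $z\in\KK$ and $f'\in\Aff_H$ with zeros $\sigma'$, let $f\in\Aff$ be the tuple with zeros $zH+\sigma'$.
Multiplication of monic polynomials is \'etale at coprime factors.
So, where $\bar z\ne0$ and $\bar\sigma'=0$, multiplicities can be computed in the coordinates $(z,f')$.
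Identify $\TT$ with $(\KK^*)^m$ by means of a basis of $\Lambda$ and put
\begin{equation*}
L(z,f')=C(zH)\,Q_H(f')/y^0\in\TT .
\end{equation*}
Choose a real $\rho_0>0$ such that the disc $|z-z_0|\le\rho_0$ contains neither $0$ nor another root of $C_0z^c=1$.
Let $U'$ be the set of pairs $(z,f')$ for which $Q_H(f')$ is defined and
\begin{equation*}
|z-z_0|\le\rho_0,\qquad\|f'\|\le1,\qquad|L_j(z,f')-1|\le\tfrac12\quad(j\in[m]).
\end{equation*}
It is closed, because the last condition keeps the determinants $\tau_k$ of $f'$ away from zero.
Let $U$ be the open set defined by the corresponding strict inequalities.

On $U'$ we have $\val Q_H(f')=\theta^0$.
Since $\theta^0$ is generic for $V_H$, this forces $\bar\sigma'=0$.
By Proposition~\ref{prop:label}, $f$ has type $\theta^0$ and label $\bar zH$, and $Q(f)/y^0\approx L$.
Now let
\begin{equation*}
F_s=(1-s)L+s\,Q(f)/y^0-(1,\dots,1).
\end{equation*}
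At a zero of $F_s$ in $U'$ we have $L\approx(1,\dots,1)$.
Applying $\chi$ gives $C_0z^c\approx1$, so $\bar z=z_0$ and the zero lies in $U$.
By Lemma~\ref{lem:degree}, $F_0$ and $F_1$ have the same number of zeros in $U$.

The zeros of $F_0$ are given by the simple root $z=z_0$ together with $Q_H(f')=y^0/C(z_0H)\in\TT_H$.
There are $N_H(\theta^0)$ of them.
A zero of $F_1$ is a solution of $Q(f)=y^0$ with label $z_0H$.
Conversely, such a solution comes from a unique pair $(z,f')$ with $\bar z=z_0$ and $\bar\sigma'=0$, and this pair lies in $U$ by
Proposition~\ref{prop:label}.
\end{proof}

\section{Cohomology of the reduced spaces}\label{sec:reduced}

Let $Y\subseteq V$ be the set of vectors for which $\Phi(v)$ is diagonal with strict diagonal.
By the cross-section theorem~\cite[Theorem~26.7]{gs} it is a symplectic submanifold.
The compact torus $S={\rm Hom}(\Lambda,{\rm U}(1))$ acts on $Y$ with moment map $\Phi\colon Y\to\Lambda_\RR$.

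Let $\theta\in\Lambda_\QQ$ be strict and generic, and put $Y_\theta=\Phi^{-1}(\theta)\subseteq Y$.
By~\eqref{eq:diag} the weights occurring in a vector of $Y_\theta$ span $\Lambda_\QQ$.
So $S$ acts with finite stabilizers and $Y_\theta$ is a compact manifold.
It is nonempty if and only if $\theta\in\Delta(V)$.
The orbifold $Y_\theta/S$ is the \term{reduced space}.
It parametrizes the vectors $v$ for which $\Phi(v)$ has spectrum $\theta$, up to the unitary groups.

For $\zeta\in S$ let $Y^\zeta_\theta$ be the set of points fixed by $\zeta$.
It is empty for all but finitely many $\zeta$.
The \term{orbifold cohomology} of the reduced space is
$\bigoplus_{\zeta\in S}H^*(Y^\zeta_\theta/S;\QQ)$, taken here without any shift of degrees.
Let $P(\theta)\in\ZZ[X]$ be its Poincar\'e polynomial and $E(\theta)$ the value at $X=-1$.

The following is a form of the usual wall-crossing for symplectic quotients, compare~\cite{kir,met}.
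We keep Notation~\ref{nota:wall}.

\begin{prop}\label{prop:E}
$E(\theta^+)-E(\theta^-)=c\,E_H(\theta^0)$.
If $P_H(\theta^0)$ has only even powers of $X$, then so does $P(\theta^+)-P(\theta^-)$.
\end{prop}
\begin{proof}
Write $S=S'\times S^1$, where $S'$ is the kernel of the character $\eta$ and $S^1$ is the circle generated by $H$.
Then $S'$ is identified with the torus $S_H$.
Let $M\subseteq Y$ be the preimage of the real segment $[\theta^-,\theta^+]$.
By~\eqref{eq:diag}, the Lie algebra of the stabilizer of a point of $M$ is contained in $\RR H$.
Thus $S'$ acts with finite stabilizers, and $M$ is a compact manifold with boundary $Y_{\theta^-}\cup Y_{\theta^+}$.

The function $h=\pair\Phi H$ induces the moment map of $S^1$ on the symplectic orbifold $M/S'$.
So $h$ is a Morse-Bott function on $M$.
Its critical set is $Z=M\cap V_H$, which is the manifold $(Y_H)_{\theta^0}$ by the proof of Lemma~\ref{lem:levi}.
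Its positive and negative normal bundles are the parts of $TY|_Z$ on which $S^1$ has positive and negative weights.

The same holds on $M^\zeta$ for each $\zeta=\zeta'w$, where $\zeta'\in S'$ and $w\in S^1$.
The critical set is then $Z^{\zeta'}$.
For a component $F$ of it let $d_\pm$ be the complex ranks of the two normal bundles in $M^\zeta$.
The circle fixes $F$ and has no zero weight on these bundles.
By~\cite[Proposition~13.4]{ab} their $S$-equivariant Euler classes are not zero divisors.
So the long exact sequences of Morse theory, for $h$ and for $-h$, split in rational $S$-equivariant cohomology.
Writing $P$ also for the Poincar\'e polynomial of a space, we find that the equivariant Poincar\'e series of $M^\zeta$ equals
\begin{equation*}
P(Y^\zeta_{\theta^\pm}/S)+\sum_F\frac{X^{2d_\pm}}{1-X^2}\,P(F/S')
\end{equation*}
for either choice of sign. Hence
\begin{equation}\label{eq:poincare}
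P(Y^\zeta_{\theta^+}/S)-P(Y^\zeta_{\theta^-}/S)=\sum_F\frac{X^{2d_-}-X^{2d_+}}{1-X^2}\,P(F/S').
\end{equation}
This proves the second assertion.

At $X=-1$ the fraction in~\eqref{eq:poincare} equals $d_+-d_-$.
Fix $\zeta'$, $F$ and $v\in F$, and split $T_vY$ into common eigenlines of $\zeta'$ and $S^1$.
A line of weight $k\ne0$ is fixed by $\zeta'w$ for exactly $|k|$ values of $w$.
So the sum of $d_+-d_-$ over all $w$ is the sum of the weights of $S^1$ on $T_vY$.
The first assertion follows once we show that this sum is $c$.

The symplectic complement of $T_vY$ in $V$ is the sum over $\delta>0$ of the planes
$\{zE_{-\delta}v-z^*E_\delta v:z\in\CC\}$, where $z^*$ is the complex conjugate.
They are mutually orthogonal for the symplectic form, because $\Phi(v)$ is diagonal.
On such a plane the form is the standard one in $z$ multiplied by
\begin{equation*}
(E_{-\delta}v,E_{-\delta}v)-(E_\delta v,E_\delta v)=\pair\delta{\theta^0}>0,
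\end{equation*}
and $S^1$ acts on $z$ with weight $-\pair\delta H$.
The weights on $V$ add up to $\sum_\omega\pair\omega H$. Subtracting those of the planes leaves $c$.
\end{proof}

\section{Types and the Kronecker cone}\label{sec:main}

\begin{theo}\label{theo:count}
Let $V$ be full, let $\theta\in\Lambda_\QQ$ be strict and generic, and let $y\in\TT$ have valuation $\theta$.
Then
\begin{equation*}
\#\{f\in\Aff(\OO):Q(f)=y\}=\sum_{\zeta\in S}\dim H^*(Y^\zeta_\theta/S;\QQ).
\end{equation*}
In particular, there is a solution if and only if $\theta\in\Delta(V)$.
\end{theo}
\begin{proof}
We show by induction on $m$ that $N(\theta)=E(\theta)$ and that $P(\theta)$ has only even powers of $X$.
If $m=0$, then $V=0$, the group is a torus, and $N=P=1$.

Let $m>0$.
The strict vectors form an open convex cone in $\Lambda_\RR$.
It contains $-\sum\omega+\varepsilon\sum_{\delta>0}\delta$, which has a negative coordinate if $\varepsilon>0$ is small.
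At a strict generic vector with a negative coordinate both $N$ and $P$ vanish, since types and spectra are nonnegative.
Join $\theta$ to such a vector, chosen in general position, by a segment.
The segment meets the proper subspaces spanned by weights in finitely many points, all as in Notation~\ref{nota:wall}.
Between these points $N$ is constant.
So is $P$, because there $\Phi$ is a proper $S$-invariant submersion.
At each of these points, Propositions~\ref{prop:N} and~\ref{prop:E} and the induction hypothesis show that $N$ and $E$ change by
the same amount and that $P$ remains even.
\end{proof}

We now remove all restrictions on $V$ and $\theta$.

\begin{theo}\label{theo:types}
Let $V$ be a polynomial representation of $G$ without trivial summands.
The set of types of $V$ is $\Delta(V)\cap\QQ^I$.
\end{theo}
\begin{proof}
\emph{Every type lies in $\Delta(V)$.}
We use induction on $\dim V$, the case $V=0$ being clear.
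By Section~\ref{sec:modules} we may assume that $V$ is full and consider only admissible tuples $f\in\Aff(\OO)$.
If $\xi=\bar\sigma\ne0$, then $V_\xi\ne V$.
The induction hypothesis, Proposition~\ref{prop:label} and Lemma~\ref{lem:levi} give
\begin{equation}\label{eq:boundary}
\bar\sigma\ne0\ \Longrightarrow\ \type(f)\in\Delta(V).
\end{equation}

Suppose now that $\bar\sigma=0$ and that $\theta=\type(f)$ is not in $\Delta(V)$.
As $\Delta(V)$ is closed, there is a strict generic $\theta'\in\Lambda_\QQ$ such that the segment $[\theta,\theta']$ misses it.
For each $a$ choose $u_a\in\CC[x]$ by applying Main Lemma~\ref{lem:main}(2) to $(f_a,R_a)$.
Since $u_a(0)\ne0$, there is a real $\rho>0$ such that no $u_a$ vanishes on the disc $|x|\le\rho$.
Then $u_a$ is a unit modulo $f'_a$ for every $f'\in\Aff$ with $\|f'\|\le\rho$.

Define $Q^u(f')$ like $Q(f')$, but with $\tau_k(f'_a,u_aR'_a)$ in place of $\tau_k(f'_a,R'_a)$ for $k<n_a$.
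The top determinants are left unchanged, so $Q^u(f')\in\TT$ by~\eqref{eq:norm}.
Changing them too would only multiply them by units.
So, by Main Lemma~\ref{lem:main}(1), $\val Q^u(f')$ is the type of $f'$ whenever it is dominant.

By Lemma~\ref{lem:move}(2) there is a path $y(s)$ from $Q^u(f)$ to $t^{\theta'}$ with valuation in $[\theta,\theta']$.
Every solution of $Q^u(f')=y(s)$ with $\|f'\|\le\rho$ has its type outside $\Delta(V)$.
By~\eqref{eq:boundary} none has $\|f'\|=\rho$.
The proof of Lemma~\ref{lem:move}(1) applies without change to $Q^u$.
There is a solution at the start of the path, so there is a solution $f'$ at its end.
It has the strict type $\theta'$, so $\val Q(f')=\theta'$ by Main Lemma~\ref{lem:main}(3).
Theorem~\ref{theo:count} gives $\theta'\in\Delta(V)$, a contradiction.

\smallskip
\emph{A rational limit of types is a type.}
Let $\type(f^{(k)})\to\theta\in\QQ^I$.
The sum of the $j$ smallest parts of $\type(f_a,R_a)$ is the least valuation of a $j\times j$ minor of the matrix of
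multiplication by $R_a$ modulo $f_a$.
These minors are polynomials in the coefficients of $f$.
So the statement that $f$ is admissible of type $\theta$ is a quantifier-free condition in the language of valued fields,
with parameters in $\KK$.

For a polynomial $F$ over $\KK$ in the coefficients, take the limit in $\RR\cup\{\infty\}$ of $\val F(f^{(k)})$ along a
fixed nonprincipal ultrafilter.
The polynomials with infinite limit form a prime ideal, and the limit is a valuation on the quotient ring.
Its field of fractions is a valued extension of $\KK$ in which our condition has a solution.
By A.~Robinson's theorem~\cite{rob}, an algebraically closed field with a nontrivial valuation is existentially closed among
valued fields. So there is a solution over $\KK$.

\smallskip
\emph{Every rational $\theta\in\Delta(V)$ is a type.}
Add a factor $\GL(1)$ to $G$, with standard representation $W$, and put
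\begin{equation*}
V^+=V\oplus\Bigl(\CC\oplus\bigoplus_a(\CC^{n_a})^{\oplus n_a}\Bigr)\otimes W .
\end{equation*}
The weights of $V^+$ span $\RR^I\times\RR$.
Its moment cone contains $(\theta,0)$.
It also contains every $(\theta',e)$ with $\theta'$ dominant and nonnegative and $e\ge\sum\theta'_{a,i}$, so it has interior points.
By convexity, $(\theta,0)$ is a limit of strict generic points of $\Delta(V^+)$.
These are types of $V^+$ by Theorem~\ref{theo:count} and Main Lemma~\ref{lem:main}(1).
Hence $(\theta,0)$ is the type of some admissible tuple for $V^+$.
Its last coordinate, $0$, is the valuation of the product of $\pair\omega\sigma$ over the new weights.
So all these factors are units, and each $R_a$ differs from the polynomial attached to $V$ by a unit modulo $f_a$.
Dropping the last polynomial, we get a tuple of type $\theta$ for $V$.
\end{proof}

Together with~\eqref{eq:kroncone} this gives the result announced in the introduction.

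\begin{theo}\label{theo:kron}
Let $\lambda$, $\mu$, $\nu$ be weakly decreasing nonnegative rational vectors with $p$, $q$, $r$ coordinates.
The following are equivalent.

(1) $\kg(k\lambda,k\mu,k\nu)>0$ for some positive integer $k$.

(2) There is an admissible triple of monic polynomials over $\OO$, of degrees $p$, $q$, $r$, whose three resultant
modules have types $\lambda$, $\mu$, $\nu$.
\end{theo}

\section{Some consequences}\label{sec:cons}

We first check the theorems by hand in the smallest case.

\begin{exam}
Let $p=q=r=2$. Up to translation,
\begin{equation*}
f_1=x^2-a_1,\qquad f_2=x^2-a_2,\qquad f_3=(x-s)^2-a_3 .
\end{equation*}
The three determinants $\tau_1$ are $T_i=4s(s^2+a_i-a_j-a_k)$, where $\{i,j,k\}=\{1,2,3\}$.
The three determinants $\tau_2$ have a common value $D$.
Given the $T_i$ and $s$, the $a_i$ are determined, and eliminating them yields
\begin{equation*}
256\,D\,s^4+32\,T_1T_2T_3\,s^3-(T_1T_2+T_1T_3+T_2T_3)^2=0 .
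\end{equation*}
Take a generic triple of size $1$ with $\frac12>\lambda_2>\mu_2>\nu_2>0$, and put $e=\lambda_2+\mu_2+\nu_2$.
The three coefficients have valuations $1$, $e$ and $2\mu_2+2\nu_2$.
The Newton polygon shows that every root has $\val s\le\nu_2$, so the $a_i$ lie in $\OO$ whenever $s$ does.

If $e<1$, three roots have valuation $(\mu_2+\nu_2-\lambda_2)/3$ and one has valuation $e-1<0$.
So $N=3$ if $\lambda_2<\mu_2+\nu_2$ and $N=0$ otherwise.
If $e>1$, then $\lambda_2<\mu_2+\nu_2$ holds automatically, all four roots lie in $\mm$, and $N=4$.
We recover the triangle inequality of A.~Higuchi, A.~Sudbery and J.~Szulc~\cite{hss}.
\end{exam}

An admissible triple of polynomials gives a $3$-way table
$x_{ijk}=\val(\alpha_i+\beta_j+\gamma_k)$.
Often its type is just the triple of marginals of this table, with a correction.

\begin{coro}\label{coro:tables}
Suppose that each polynomial of an admissible triple has distinct zeros.
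Put $d_{ii'}=\val(\alpha_i-\alpha_{i'})$ and
\begin{equation*}
\lambda_i=\sum_{j,k}x_{ijk}+\sum_{i'>i}d_{ii'}-\sum_{i'<i}d_{ii'},
\end{equation*}
and define $\mu$ and $\nu$ in the same way.
If every difference $\lambda_i-\lambda_{i+1}$ exceeds twice the largest of the numbers $d_{ii'}$, and likewise for $\mu$ and $\nu$, then
$(\lambda,\mu,\nu)\in\Kron(p,q,r)$.
\end{coro}
\begin{proof}
The term of~\eqref{eq:sylvester} indexed by $J$ has valuation $\sum_{i\in J}\lambda_i-2\sum d_{ii'}$, where the second sum
runs over the pairs $i<i'$ with $i\in J$ and $i'\notin J$.
If there are $l$ such pairs, then $J$ is turned into $\{p-k+1,\dots,p\}$ by $l$ moves $i\mapsto i+1$.
So this last set gives the only term of least valuation, and $\val Q(f_1,R_1)=\lambda$.
The same holds for $\mu$ and $\nu$.
Apply Main Lemma~\ref{lem:main}(1) and Theorem~\ref{theo:kron}.
\end{proof}

Theorem~\ref{theo:kron} can also be stated without valuations.
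Let $\mathcal D$ be the set of triples of complex monic polynomials of degrees $p$, $q$, $r$, with all zeros in the closed unit disc
and with no sum $\alpha_i+\beta_j+\gamma_k$ equal to zero.
Let $s_{a,1}\le s_{a,2}\le\cdots$ be the singular values of the matrix of multiplication by $R_a$ on $\CC[x]/(f_a)$, in the
monomial basis.

\begin{coro}\label{coro:singular}
Let $H\in\ZZ^{p+q+r}$.
The inequality $\pair H{(\lambda,\mu,\nu)}\ge0$ holds for all partitions with at most $p$, $q$, $r$ parts and $\kg(\lambda,\mu,\nu)>0$
if and only if the function $\prod_{a,i}s_{a,i}^{H_{a,i}}$ is bounded on $\mathcal D$.
\end{coro}
\begin{proof}
The function is semialgebraic, so it extends to triples over $\KK$.
By the Tarski-Seidenberg principle, a real bound on $\mathcal D$ remains valid over $\KK$, while an unbounded function takes a value
greater than $1/t$.
So the function is bounded if and only if its valuation is nonnegative at every admissible $f$ with $\|f\|\le1$.
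Unitary matrices over $\KK$ are invertible over $\OO$, so a singular value decomposition is a Smith normal form.
The valuation of the function is therefore $\pair H{\type(f)}$.
Multiplying all zeros by a nonzero complex number does not change the type, so every type occurs with $\|f\|\le1$.
Now apply Theorem~\ref{theo:kron}.
\end{proof}

\begin{rems}\label{rems:final}
(1) Take $V=\bigwedge^d\CC^n$ in Theorem~\ref{theo:types}.
There is a single polynomial $f$, and
$R(\sigma_i)=\prod_{J}\sum_{j\in J}\sigma_j$, where $J$ runs over the subsets of $[n]$ with $d$ elements that contain $i$.
A partition $\lambda$ with at most $n$ parts is the type of some $\OO[x]/(f,R)$ if and only if some $s_{k\lambda}$ occurs in a plethysm $h_l[e_d]$.

(2) Theorem~\ref{theo:kron} can be read from right to left as a statement about resultants.
For instance, the triples of types are closed under addition.
We do not know a direct proof of this.

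(3) The factor $k$ is needed even for polynomials over $\CC[[t]]$.
The polynomials $f_1=f_2=x(x-1)$ and $f_3=(x-t)(x+2-t)$ give $\lambda=\mu=\nu=(1,1)$.
Here $\kg(\lambda,\mu,\nu)=0$ and $\kg(2\lambda,2\mu,2\nu)=1$.
\end{rems}

\section{Proofs of the lemmas of Section~\ref{sec:hankel}}\label{sec:proofs}

Put $A=\OO[x]/(f)$ and $B(w,w')=\ell_f(Rww')$.
The matrix $(\ell_f(x^{i+j}))_{0\le i,j<n}$ has determinant $\pm1$.
Hence the Gram matrix of $B$, in any basis of $A$, has the same Smith normal form as multiplication by $R$.
Let $D_k=(-1)^{\binom k2}\tau_k$.
It is the Gram determinant of any monic polynomials of degrees $0,\dots,k-1$.

\begin{proof}[Proof of Main Lemma~\ref{lem:main}]
(1) Since no $D_k$ vanishes, there are monic polynomials $P_0,\dots,P_{n-1}\in\KK[x]$, with $\deg P_k=k$, that are orthogonal for $B$.
They satisfy
\begin{equation}\label{eq:norms}
B(P_k,P_k)=D_{k+1}/D_k=(-1)^kQ_{n-k}.
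\end{equation}
Multiplication by $x$ is self-adjoint. With $P_{-1}=0$ and $P_n=f$ we get the usual recurrence
\begin{equation*}
P_{k+1}=(x-a_k)P_k-b_kP_{k-1},\qquad b_k=-Q_{n-k}/Q_{n-k+1}\quad(k\ge1).
\end{equation*}
By hypothesis all $b_k$ lie in $\OO$.
Suppose that some $a_k$ does not, and let $a$ be one of least valuation.
By the recurrence, $f(ax)/a^n$ reduces to $\prod_k(x-\overline{a_k/a})$, which vanishes at $1$.
But it reduces to $x^n$, because $f\in\OO[x]$.
So all $a_k$ lie in $\OO$, and the $P_k$ are a basis of $A$.
In this basis the Gram matrix is diagonal with entries~\eqref{eq:norms}.

(2) For a symmetric polynomial $F$ in $k$ variables put
\begin{equation*}
\Psi_k(F)=\frac1{k!}\,\ell_f^{\otimes k}\Bigl(F\cdot\prod_iR(x_i)\cdot\prod_{i<j}(x_i-x_j)^2\Bigr).
\end{equation*}
Expanding the determinants shows that
\begin{equation*}
\det\bigl(\ell_f(Rx^{i_a+j_b})\bigr)_{a,b\in[k]}=
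\frac1{k!}\,\ell_f^{\otimes k}\Bigl(\prod_iR(x_i)\cdot\det(x_b^{i_a})\det(x_b^{j_a})\Bigr).
\end{equation*}
So each $k\times k$ minor of the Gram matrix is, up to sign, the value of $\Psi_k$ at a product of two Schur polynomials.
It is thus an integer combination of the values $\Psi_k(m_\kappa)$ at the monomial symmetric polynomials with exponents at most $2n$.
For $u=\sum_{j=0}^{2n}u_jx^j$ the same identity gives
\begin{equation*}
\pm\tau_k(f,uR)=\Psi_k\bigl(u(x_1)\cdots u(x_k)\bigr)=\sum_\kappa\Psi_k(m_\kappa)\,u_{\kappa_1}\cdots u_{\kappa_k}.
\end{equation*}
Different $\kappa$ give different monomials in the $u_j$.
Choose the complex numbers $u_j$ outside a suitable hypersurface.
Then $u$ is a unit modulo $f$ and $\val\tau_k(f,uR)=\min_\kappa\val\Psi_k(m_\kappa)$ for every $k$.
This is at most the least valuation of a $k\times k$ minor, which is the sum of the $k$ smallest parts of the type.
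Equality holds, since $\pm\tau_k(f,uR)$ is itself such a minor for $uR$, and $uR$ has the same type as $R$.

(3) Suppose first that $Q(f,R)$ is defined and has strict valuation.
Then all $b_k$ lie in $\mm$, so $\bar P_k=\prod_{j<k}(x-\bar a_j)$.
The matrix $\mathcal J$ of multiplication by $x$ in the basis $(P_k)$ is triangular modulo $\mm$, and its diagonal entries
$\bar a_k$ are the zeros of $\bar f$.
Let $u$ be a unit modulo $f$.
The Gram matrix for $uR$ in this basis is the diagonal Gram matrix for $R$ multiplied by $u(\mathcal J)$.
Taking leading principal minors we get
\begin{equation}\label{eq:unit}
\tau_k(f,uR)\approx\tau_k(f,R)\prod_{j<k}\bar u(\bar a_j).
\end{equation}
Now suppose only that the type is strict, and choose $u$ as in (2).
Applying~\eqref{eq:unit} to $uR$ and the unit $u^{-1}$ proves the first assertion.
The second is then~\eqref{eq:unit} with all $\bar a_j$ equal to $b$.
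\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
We have $A=\bigoplus_bA_b$, where $A_b=\OO[x]/(f_b)$.
The polynomial $F_b=f/f_b$ is a unit of $A_b$, and partial fractions give $\ell_f(w)=\sum_b\ell_{f_b}(w/F_b)$.
So $B$ is the orthogonal sum of the forms of the pairs $(f_b,R/F_b)$.
These pairs have strict types.
By the preceding proof their orthogonal polynomials lie in $\OO[x]$ and reduce to powers of $x-b$.

For $i\in[n]$ let $l_i$ be the number of $k>i$ with $\xi_k=\xi_i$.
Let $w_i\in A_{\xi_i}$ be the orthogonal polynomial of degree $l_i$.
The $w_i$ are an orthogonal basis of $A$.
By~\eqref{eq:norms} and Main Lemma~\ref{lem:main}(3),
\begin{equation}\label{eq:wi}
B(w_i,w_i)\approx(-1)^{l_i}\,\frac{Q_j(f_{\xi_i},R)}{\prod'_k(\xi_i-\xi_k)},
\end{equation}
with $j$ as in the statement. This has valuation $\theta_i$.

Let $\pi_i=\prod_{k>i}(x-\xi_k)$, a monic polynomial of degree $n-i$, and write $\pi_i=\sum_kM_{ki}w_k$.
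Comparing orders of vanishing at each $b$ modulo $\mm$ shows that $\bar M_{ki}=0$ for $k>i$ and that
$\bar M_{ii}=\prod'_{k>i}(\xi_i-\xi_k)$.
Expand the Gram determinant $D_{n+1-i}$ of $\pi_i,\dots,\pi_n$ by the Cauchy-Binet formula.
Since $\theta$ is strict, the term given by $w_i,\dots,w_n$ is the only one of least valuation. Therefore
\begin{equation*}
D_{n+1-i}\approx\prod_{k\ge i}\bar M_{kk}^{\,2}\,B(w_k,w_k),\qquad\text{so}\qquad
Q_i(f,R)\approx(-1)^{n-i}\,\bar M_{ii}^{\,2}\,B(w_i,w_i).
\end{equation*}
The product $\bar M_{ii}$ has $n-i-l_i$ factors.
Substituting~\eqref{eq:wi} gives the formula of the lemma.
\end{proof}

\end{document}
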